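\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand\CC{\mathbb{C}}
\newcommand\GG{\mathbb{G}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Bir{\operatorname{Bir}}
\newcommand\rdim{\operatorname{rdim}}
\newcommand\ed{\operatorname{ed}}
\newcommand\Sym{\operatorname{S}}
\newcommand\GL{\mathrm{GL}}
\newcommand\mult{\operatorname{mult}}
\newcommand\ord{\operatorname{ord}}
\newcommand\trdeg{\operatorname{trdeg}}
\newcommand\fm{\mathfrak{m}}

\begin{document}

\title[Essential dimension and the Jordan property]{Essential dimension and the Jordan property without boundedness of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

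\begin{abstract}
We give a short proof of Reichstein's bound on the representation dimension of a finite group in terms of its essential dimension. It includes a proof of the Jordan property for rationally connected varieties, with explicit constants, which uses neither the minimal model program nor Birkar's boundedness theorem.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of C.~Jordan~\cite{jordan}, for each $q$ there is an integer $J(q)$ such that every finite subgroup of $\GL_q(\CC)$ has an abelian subgroup of index at most $J(q)$. (For elementary proofs and explicit values, see~\cite{muller}.) J.-P.~Serre~\cite{serre} found the same behavior in the group $\Bir(\PP^2)$ of birational automorphisms of the plane. The extension to all dimensions is due to Y.~Prokhorov and C.~Shramov~\cite{ps} and C.~Birkar~\cite{birkar2}. In what follows, the base field $k$ has characteristic $0$, and rational connectedness is a geometric property of a smooth projective model.

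\begin{theorem} \label{thm.jordan}
For each $n \geqslant 1$ there is an integer $j(n)$ such that, for any rationally connected variety $X$ of dimension $n$, every finite subgroup of $\Bir(X)$ contains a normal abelian subgroup of index at most $j(n)$.
\end{theorem}

Z.~Reichstein used this result to compare two invariants of a finite group $G$. The {\em representation dimension} $\rdim_k(G)$ is the least $q$ for which $G$ embeds in $\GL_q(k)$. The {\em essential dimension} $\ed_k(G)$ is the least dimension of a $k$-variety $X$ with a faithful $G$-action that receives a dominant equivariant rational map $V \dasharrow X$ from a linear representation $V$. One always has $\ed_k(G) \leqslant \rdim_k(G)$. The main theorem of~\cite{reichstein} is a bound in the opposite direction.

\begin{theorem} \label{thm.main} {\rm (\cite[Theorem 2]{reichstein})}
Let $j(n)$ be any integer for which Theorem~\ref{thm.jordan} holds, and put $r(n) = nj(n)$. Let $G$ be a finite group of exponent $e$ with $\ed_k(G) \leqslant n$, where $k$ contains a primitive $e$th root of unity. Then

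(a) $\rdim_k(G) \leqslant r(n)$, and

(b) $G$ embeds in the group $\GG_m^{r(n)} \rtimes \Sym_{r(n)}$ of monomial matrices.
\end{theorem}

Its principal application in~\cite{reichstein} is the following.

\begin{theorem} \label{thm.appl} {\rm (\cite[Theorem 3]{reichstein})}
For each $N \geqslant 1$ let $H_N$ be a subgroup of $(\ZZ/N\ZZ)^*$. If $|H_N| \to \infty$, then $\ed_k((\ZZ/N\ZZ) \rtimes H_N) \to \infty$.
\end{theorem}

The passage from Theorem~\ref{thm.jordan} to Theorem~\ref{thm.main} is brief, and we keep Reichstein's argument for it. The difficulty of Theorem~\ref{thm.main} lies in the existence of $j(n)$. To our knowledge, the only proof so far runs the equivariant minimal model program, lifts rationally connected subvarieties along the resulting contractions~\cite{ps}, and appeals to the boundedness of terminal Fano varieties~\cite{birkar1, birkar2}. It supplies no explicit constant in general dimension; see~\cite[Section 8]{moraga}. For $p$-groups, explicit bounds were recently obtained by O.~Haution~\cite{haution} using Chern numbers. Such bounds do not reach the groups $(\ZZ/p\ZZ) \rtimes (\ZZ/p\ZZ)^*$, whose Sylow subgroups are cyclic.

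In this note we prove all three theorems from textbook results. We will see that one can take $j(n) = \tilde{j}(n)^2$, where
\begin{equation} \label{e.constant}
\tilde{j}(n) = \prod_{i=1}^n c_i \, J(c_i), \qquad c_i = (2i^2 + i)^i .
\end{equation}
Apart from Jordan's theorem, Chow coordinates, and basic facts on finite groups and valuations, we use the following.

\begin{itemize}
\item Resolution of singularities and of base loci can be carried out equivariantly for a finite group~\cite[Chapter 3]{kollar-res}.

\smallskip
\item A smooth projective rationally connected complex variety $Y$ of positive dimension carries a free rational curve $\Gamma$. It satisfies $K_Y \cdot \Gamma < 0$, and $D \cdot \Gamma \geqslant 0$ for every effective divisor $D$~\cite[II.3 and IV.3]{kollar-rc}.

\smallskip
\item (Kawamata--Viehweg) If $M$ is a nef and big divisor on a smooth complex projective variety $Y$, then $H^1(Y, K_Y + M) = 0$~\cite[Theorem 4.3.1]{lazarsfeld}.
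\end{itemize}

The simplification comes from asking for less than a Mori fiber space. Any equivariant rational fibration whose fibers have bounded degree will do; their singularities and canonical class play no role. The next proposition provides such a fibration, in the language of fields. We write $EW^m$ for the $E$-span of all products of $m$ elements of $W$.

\begin{proposition} \label{prop.fib}
Let $k$ be a countable algebraically closed subfield of $\CC$, let $F$ be the function field of a rationally connected $k$-variety of dimension $n \geqslant 1$, and let $G \subset \Aut(F/k)$ be a finite group. Put $b = n(2n+1)$. Then there exist a $G$-stable intermediate field $k \subset E \subset F$ with $d = \trdeg_E(F) \geqslant 1$ and a $G$-stable finite-dimensional $k$-subspace $W \subset F$, such that the ratios of elements of $W$ generate $F$ over $k$ and
\begin{equation} \label{e.hilbert}
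\dim_E (EW^m) \leqslant \binom{bm + d - 1}{d} \quad \text{for every $m \geqslant 1$.}
\end{equation}
\end{proposition}

The techniques behind Proposition~\ref{prop.fib} are well known. Lemma~\ref{lem.short} combines the classical termination of adjunction, which goes back to Castelnuovo and Enriques, with Demailly's criterion for adjoint systems in terms of Seshadri constants~\cite{demailly}. Lemma~\ref{lem.chain} is a form of Campana's quotient by chains of curves~\cite{campana81}. Lemma~\ref{lem.order} is the differentiation argument of Nadel~\cite{nadel}, Campana~\cite{campana91} and Ein--K\"uchle--Lazarsfeld~\cite{ekl}. The closest earlier results are those of Nakamaye~\cite{nakamaye} and Hwang--Keum~\cite{hk}, who obtained fibrations from small Seshadri constants; see also~\cite{ai}. What appears to be new is the application of these methods to an invariant birational linear system of least degree, and the observation that the outcome suffices for Theorem~\ref{thm.jordan}.

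\section{Proof of Proposition~\ref{prop.fib}}

Put $a = 2n+1$, so that $b = na$. Let $X$ be a smooth projective $k$-variety with function field $F$. For a divisor $D$ on $X$ we view $H^0(X, D)$ as a subspace of $F$, and we call $D$ {\em birational} if the ratios of elements of this subspace generate $F$.

A point of $X(\CC)$ is {\em generic} if it lies on no proper closed subvariety defined over $k$. Evaluation identifies generic points with $k$-embeddings $F \hookrightarrow \CC$, so the group $\Sigma = \Aut(\CC/k)$ permutes them transitively. Since $k$ is countable, an irreducible curve in $X_{\CC}$ through a generic point has only countably many non-generic points.

\begin{lemma} \label{lem.short}
There exist a smooth projective $G$-variety $X$ with function field $F$ and a $G$-invariant birational divisor $L$ on $X$, such that every generic point $x$ lies on an irreducible curve $C \subset X_{\CC}$ with
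\begin{equation} \label{e.short}
L \cdot C < a \, \mult_x(C).
\end{equation}
\end{lemma}

\begin{proof}
Start with any smooth projective $G$-variety $Y$ with function field $F$, and a free rational curve $\Gamma$ on $Y_{\CC}$. On each model we take the canonical divisor to be the divisor of $df_1 \wedge \dots \wedge df_n$, for a fixed transcendence basis $f_1, \dots, f_n$ of $F^G$ over $k$. Thus $K_Y$ is $G$-invariant.

There are $G$-invariant birational divisors $D$ on $Y$, for instance the sum of the translates of a very ample divisor. For each of them $D \cdot \Gamma$ is a non-negative integer. Choose $D$ so that this integer is minimal. Since $K_Y \cdot \Gamma < 0$, the divisor $K_Y + D$ is not birational.

Let $\mu \colon X \to Y$ be an equivariant resolution of the base locus of $|D|$, and let $L$ be $\mu^* D$ minus the fixed part of $|\mu^* D|$. Then $L$ is $G$-invariant, birational and base point free, hence nef and big. As $\mu_* L \leqslant D$, we have $H^0(X, K_X + L) \subset H^0(Y, K_Y + D)$. The ratios of elements of $H^0(X, K_X + L)$ therefore lie in a proper subfield of $F$ containing $k$. Choose two distinct $k$-embeddings $F \hookrightarrow \CC$ which agree on this subfield. They are generic points $x \neq y$ for which the evaluation map
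\begin{equation} \label{e.eval}
H^0(X_{\CC}, K_X + L) \longrightarrow \CC^2, \qquad s \mapsto (s(x), s(y))
\end{equation}
is not surjective.

Suppose that the conclusion of the lemma fails at some generic point. Applying $\Sigma$, we see that it fails at both $x$ and $y$. Let $\beta \colon X' \to X_{\CC}$ be the blow-up of these two points, with exceptional divisors $T_x$ and $T_y$. Then $\beta^* L - aT_x$ and $\beta^* L - aT_y$ are nef. The divisor $M = \beta^* L - nT_x - nT_y$ is thus nef and big, because
\[ aM = n(\beta^* L - aT_x) + n(\beta^* L - aT_y) + \beta^* L . \]
Since $K_{X'} + M = \beta^*(K_X + L) - T_x - T_y$, the vanishing of $H^1(X', K_{X'} + M)$ implies that~\eqref{e.eval} is surjective, a contradiction.
\end{proof}

Fix $X$ and $L$ as in the lemma. An irreducible curve which passes through a generic point $x$ and satisfies~\eqref{e.short} will be called {\em short} (at $x$). Both $G$ and $\Sigma$ permute the short curves. We define
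\[ W = H^0(X, L), \qquad E = \{ f \in F \mid \text{$f$ is constant on every short curve} \} . \]
The subspace $W$ and the subfield $E$ are $G$-stable, and the ratios of elements of $W$ generate $F$. It remains to show that $d \geqslant 1$ and that~\eqref{e.hilbert} holds.

For generic points $x$ and $y$, write $x \to y$ if $y$ lies on a curve which is short at $x$. In particular, $x \to x$. Let $S_i(x)$ be the set of endpoints of chains $x = x_0 \to x_1 \to \dots \to x_i$ of generic points. These sets increase with $i$, and all of them lie in the fiber
\[ \Phi(x) = \{ \text{generic points $y$} \mid \text{$f(y) = f(x)$ for all $f \in E$} \} . \]
As $S_1(x)$ is infinite, so is $\Phi(x)$. Hence $F$ is not finite over $E$, that is, $d \geqslant 1$.

\begin{lemma} \label{lem.chain}
$S_n(x)$ is Zariski dense in $\Phi(x)$.
\end{lemma}

\begin{proof}
Let $Z_i(x)$ be the Zariski closure of $S_i(x)$ in $X_{\CC}$. Since $Z_i(\sigma x) = \sigma Z_i(x)$ for $\sigma \in \Sigma$, its dimension $\delta_i$ is independent of $x$. We have $1 \leqslant \delta_1 \leqslant \delta_2 \leqslant \dots \leqslant n$, so $\delta_i = \delta_{i+1}$ for some $i \leqslant n$. Let $P(x)$ be the union of the $\delta_i$-dimensional components of $Z_i(x)$.

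Embed $X$ in a projective space over $k$, and scale the Chow coordinates of $P(x)$ so that one of them is $1$. They are then fixed by $\Aut(\CC/k(x))$, so they have the form $f_1(x), \dots, f_l(x)$ with $f_1, \dots, f_l \in F$. Applying $\Sigma$, we find that $P(y)$ has Chow coordinates $f_1(y), \dots, f_l(y)$ for every generic point $y$.

Let $C$ be short at a generic point $y$. For each generic point $z \in C$ we have $S_i(z) \subset S_{i+1}(y)$. Since $\delta_i = \delta_{i+1}$, it follows that $P(z)$ is a union of components of $Z_{i+1}(y)$. This leaves finitely many possibilities for $P(z)$, so $f_1, \dots, f_l$ are constant on $C$. Thus $f_1, \dots, f_l \in E$, and $P$ is constant on $\Phi(x)$.

Being dense in $Z_i(x)$, the set $S_i(x)$ contains a point $y$ of $P(x)$. Then $y \in P(x) = P(y)$. By applying $\Sigma$ we conclude that $y \in P(y)$ for {\em every} generic point $y$. Therefore $\Phi(x) \subset P(x) \subset Z_n(x)$.
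\end{proof}

Now fix a generic point $x$, and regard $\CC$ as an $E$-algebra by evaluation at $x$. Set
\[ B = \CC \otimes_E F, \qquad B_m = \CC \otimes_E EW^m \subset B . \]
A point $y \in \Phi(x)$ is an $E$-embedding $F \hookrightarrow \CC$, so it defines a homomorphism $B \to \CC$, $s \mapsto s(y)$. Let $\fm_y$ be its kernel, and let $\ord_y(s) = \sup \{ t \mid s \in \fm_y^t \}$.

Choose a transcendence basis $u_1, \dots, u_d$ of $F/E$ and an affine $E$-variety $U$ with function field $F$ on which these functions are \'etale coordinates. Then $B$ is a localization of the coordinate ring of the smooth scheme $U_{\CC}$, and $\Phi(x)$ is the complement in $U(\CC)$ of countably many nowhere dense closed subsets. This has two consequences. First, $\bigoplus_t \fm_y^t/\fm_y^{t+1}$ is the polynomial ring over $\CC$ in the $d$ elements $1 \otimes u_i - u_i(y) \otimes 1$. Second, a non-zero element of $B$ cannot vanish on all of $\Phi(x)$.

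\begin{lemma} \label{lem.order}
Let $y \to z$ be points of $\Phi(x)$, and let $s \in B_m$ have finite order $t$ at $z$. Then $\ord_y(s) < t + am$.
\end{lemma}

\begin{proof}
We use induction on $t$. Suppose $t = 0$, and let $C$ be a curve through $z$ which is short at $y$. Each $f \in E$ has the constant value $f(x)$ on $C$, so restriction to $C$ defines a homomorphism $B \to \mathcal{O}_{C, y}$. It takes $s$ to a section of $\mathcal{O}_C(mL)$, which is non-zero because $s(z) \neq 0$. On the normalization of $C$, this section has at least $\ord_y(s) \mult_y(C)$ zeros above $y$, counted with multiplicity. Hence
\[ \ord_y(s) \, \mult_y(C) \leqslant m L \cdot C < am \, \mult_y(C), \]
as required.

Suppose $t \geqslant 1$. The numbers $u_1(z), \dots, u_d(z)$ are algebraically independent over $E$, so the partial derivatives with respect to them extend to $E$-linear derivations $\partial_1, \dots, \partial_d$ of $\CC$. Let these act on $B = \CC \otimes_E F$ through the first factor. They preserve $B_m$, and by the Leibniz rule they lower the order at any point by at most $1$. Put $\xi_i = 1 \otimes u_i - u_i(z) \otimes 1$, and write $s \equiv Q(\xi_1, \dots, \xi_d)$ modulo $\fm_z^{t+1}$, where $Q$ is a non-zero form of degree $t$ over $\CC$. Then
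\[ \partial_i s \equiv - \frac{\partial Q}{\partial \xi_i} \pmod{\fm_z^t}, \]
so $\ord_z(\partial_i s) = t - 1$ for some $i$. By the induction assumption,
\[ \ord_y(s) - 1 \leqslant \ord_y(\partial_i s) < t - 1 + am . \qedhere \]
\end{proof}

To finish the proof of Proposition~\ref{prop.fib}, let $0 \neq s \in B_m$. As a function on $\Phi(x)$, $s$ is not identically zero, and it is the restriction of a rational function on $X_{\CC}$ which is regular at all generic points. By Lemma~\ref{lem.chain} there is a chain $x = x_0 \to \dots \to x_n$ with $s(x_n) \neq 0$. Applying Lemma~\ref{lem.order} $n$ times, we obtain $\ord_x(s) < nam = bm$. Thus $B_m$ injects into $B/\fm_x^{bm}$, and
\[ \dim_E(EW^m) = \dim_{\CC}(B_m) \leqslant \dim_{\CC}(B/\fm_x^{bm}) = \binom{bm + d - 1}{d} . \]
This is~\eqref{e.hilbert}.
\qed

\section{Proof of Theorem~\ref{thm.jordan}}
\label{sect.jordan}

A variety together with a finite group of birational automorphisms is defined over a finitely generated field. Passing to the algebraic closure of that field, we may assume that $k$ is a countable algebraically closed subfield of $\CC$. Following the strategy of~\cite{ps}, we carry a fixed point through the induction; ours takes the form of a valuation. All valuations are Krull valuations, trivial on $k$.

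\smallskip
Claim: Let $F$ be the function field of an $n$-dimensional rationally connected $k$-variety. Then every finite group $G \subset \Aut(F/k)$ has an abelian subgroup of index at most $\tilde{j}(n)$ which fixes a valuation of $F$ with residue field $k$.

\smallskip
A finite group with an abelian subgroup of index $i$ has a normal abelian subgroup of index at most $i^2$~\cite[Theorem 1.41]{isaacs}. So the claim implies the theorem, with $j(n) = \tilde{j}(n)^2$.

For $n = 0$ the claim is trivial, with $\tilde{j}(0) = 1$. Let $n \geqslant 1$, and take $E$, $W$ and $d$ from Proposition~\ref{prop.fib}. Let $G_0$ be the kernel of the action of $G$ on $E$. A variety dominated by a rationally connected variety is rationally connected, so the induction assumption applies to $G/G_0 \subset \Aut(E/k)$. It yields a subgroup $G_1 \supset G_0$ of index at most $\tilde{j}(n-d) \leqslant \tilde{j}(n-1)$ in $G$, such that $G_1/G_0$ is abelian and fixes a valuation $v$ of $E$ with residue field $k$.

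We first make the group abelian. Let $R$ be the valuation ring of $v$ and $\mathfrak{p}$ its maximal ideal. The $R$-module $\Lambda = RW \subset F$ is finitely generated and torsion-free, hence free. By~\eqref{e.hilbert} its rank is
\[ q = \dim_E(EW) \leqslant \binom{b + d - 1}{d} \leqslant b^d \leqslant c_n . \]
The action of $G_1$ on $\Lambda/\mathfrak{p}\Lambda$ is a representation $\rho \colon G_1 \to \GL_q(k)$. An element $g \in G_0$ acts $R$-linearly on $\Lambda$. Its eigenvalues are roots of unity, so its characteristic polynomial has coefficients in $k$ and equals that of $\rho(g)$. If $\rho(g) = 1$, then $g$ is unipotent and of finite order on $EW$; it thus acts trivially on $W$, and hence on $F$. This shows that $G_1$ embeds in $(G_1/G_0) \times \rho(G_1)$. By Jordan's theorem for $\rho(G_1)$, there is an abelian subgroup $G_2 \subset G_1$ of index at most $J(c_n)$.

Next we extend the valuation. Choose a $k$-basis $w_0, w_1, \dots$ of $W$ consisting of eigenvectors for $G_2$. The ratios $w_i/w_0$ generate $F$, so they include a transcendence basis $t = (t_1, \dots, t_d)$ of $F/E$. Put $h = [F : E(t)]$. Monomials in the $w_i/w_0$ span $F$ over $E(t)$, so for some $l$ there is a basis $f_1, \dots, f_h$ of $F$ over $E(t)$ inside $w_0^{-l} EW^l$. The products $f_i t^{\alpha}$, with $t^{\alpha}$ a monomial of degree at most $m$, are linearly independent over $E$ and lie in $w_0^{-m-l} EW^{m+l}$. By~\eqref{e.hilbert},
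\[ h \binom{m + d}{d} \leqslant \binom{b(m + l) + d - 1}{d} . \]
Letting $m \to \infty$, we obtain $h \leqslant b^d \leqslant c_n$.

Define a valuation $v'$ of $E(t)$ by
\[ v' \Big( \sum_{\alpha} \lambda_{\alpha} t^{\alpha} \Big) = \min_{\lambda_{\alpha} \neq 0} \, (\alpha, v(\lambda_{\alpha})) \in \ZZ^d \times v(E^*) \qquad (\lambda_{\alpha} \in E), \]
where the order is lexicographic. Its residue field is $k$. It is fixed by $G_2$, which fixes $v$ and multiplies each $t_i$ by constants. Since $[F : E(t)] = h$, there are at least one and at most $h$ extensions of $v'$ to $F$ with values in the divisible hull of its value group, and their residue fields are algebraic over $k$, hence equal to $k$; see~\cite[Chapter VI]{zs}. The group $G_2$ permutes these extensions. The stabilizer $A \subset G_2$ of one of them is abelian, and
\[ [G : A] \leqslant \tilde{j}(n-1) \, J(c_n) \, c_n = \tilde{j}(n) . \]
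The claim follows.
\qed

\section{Proof of Theorems~\ref{thm.main} and~\ref{thm.appl}}

Suppose $\ed_k(G) \leqslant n$, and let $V \dasharrow X$ be a dominant equivariant rational map from a representation to a faithful $G$-variety of dimension at most $n$. The $n$-dimensional variety $X \times \PP^{n - \dim X}$ is unirational, hence rationally connected. Theorem~\ref{thm.jordan} gives an abelian subgroup $A \subset G$ with $[G : A] \leqslant j(n)$. So far no roots of unity have been used.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
The group $A$ has a faithful diagonal representation of dimension $n$. This is a result of Buhler and Reichstein~\cite[Theorem 6.1]{br}; here is a standard argument for it. Choose coordinates $z_1, \dots, z_l$ on $V$ which are eigenvectors for $A$. The lexicographic valuation $\nu \colon k(V)^* \to \ZZ^l$ in these coordinates is $A$-invariant and has residue field $k$. If $f$ is an eigenvector, then so is $f/z^{\nu(f)}$, and the latter is $A$-invariant because it has a non-zero residue in $k$. Thus $f$ has the same character as $z^{\nu(f)}$. The values of $\nu$ on the eigenvectors in $k(X) \subset k(V)$ form a subgroup of $\ZZ^l$. Its rank is at most $n$, since functions with linearly independent values are algebraically independent. Hence the characters of $A$ occurring in $k(X)$ form a group with $n$ generators $\chi_1, \dots, \chi_n$. As $k(X)$ is a faithful $A$-module and is the sum of its eigenspaces, $\chi_1 \oplus \dots \oplus \chi_n$ is faithful.

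As in~\cite{reichstein}, we now induce this representation from $A$ to $G$. The result is a faithful representation of $G$ by monomial matrices of size $n[G : A] \leqslant r(n)$. Adding trivial summands if necessary, we obtain both (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.appl}]
Let $G = (\ZZ/N\ZZ) \rtimes H_N$, suppose $\ed_k(G) \leqslant n$, and take $A$ as above. The subgroup $A \cap (\ZZ/N\ZZ)$ is generated by a divisor $l \leqslant j(n)$ of $N$. Every element of $A \cap H_N$ centralizes this subgroup, and so is congruent to $1$ modulo $N/l$. Hence $|A \cap H_N| \leqslant l$ and $|H_N| \leqslant j(n)^2$. For a given $n$, this holds for only finitely many $N$.
\end{proof}

\begin{example}
Let $p$ be a prime, $H \subset (\ZZ/p\ZZ)^*$ a subgroup, $G = (\ZZ/p\ZZ) \rtimes H$, and $n = \ed_k(G)$. A non-abelian subquotient of $G$ has the form $(\ZZ/p\ZZ) \rtimes H'$ with $H' \subset H$. If it embeds in $\GL_q(\CC)$, then $|H'| \leqslant q$, because $H'$ permutes the non-trivial characters of $\ZZ/p\ZZ$ freely (cf.~\cite[Lemma 8]{reichstein}). In Section~\ref{sect.jordan} Jordan's theorem is applied only to subquotients of $G$, so here we may replace $J(c_i)$ by $c_i$ in~\eqref{e.constant}. Every abelian subgroup of $G$ has index at least $|H|$, and therefore
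\[ |H| \leqslant \prod_{i=1}^n c_i^2 \leqslant (2n^2 + n)^{n(n+1)} . \]
In particular, there is an absolute constant $\gamma > 0$ such that
\[ \ed_k((\ZZ/p\ZZ) \rtimes (\ZZ/p\ZZ)^*) \geqslant \gamma \sqrt{\frac{\log p}{\log \log p}} \]
for every odd prime $p$.
\end{example}

\begin{thebibliography}{99}

\bibitem{ai} F.~Ambro and A.~Ito, {\em Successive minima of line bundles}, arXiv:1901.09341.

\bibitem{birkar1} C.~Birkar, {\em Anti-pluricanonical systems on Fano varieties}, Ann. of Math. (2) {\bf 190} (2019), 345--463.

\bibitem{birkar2} C.~Birkar, {\em Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. (2) {\bf 193} (2021), 347--405.

\bibitem{br} J.~Buhler and Z.~Reichstein, {\em On the essential dimension of a finite group}, Compositio Math. {\bf 106} (1997), 159--179.

\bibitem{campana81} F.~Campana, {\em Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact}, Invent. Math. {\bf 63} (1981), 187--223.

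\bibitem{campana91} F.~Campana, {\em Une version g\'eom\'etrique g\'en\'eralis\'ee du th\'eor\`eme du produit de Nadel}, Bull. Soc. Math. France {\bf 119} (1991), 479--493.

\bibitem{demailly} J.-P.~Demailly, {\em Singular Hermitian metrics on positive line bundles}, in Complex algebraic varieties (Bayreuth, 1990), Lecture Notes in Math. {\bf 1507}, Springer, 1992, 87--104.

\bibitem{ekl} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, {\em Local positivity of ample line bundles}, J. Differential Geom. {\bf 42} (1995), 193--219.

\bibitem{haution} O.~Haution, {\em Essential $p$-dimension and Chern numbers}, arXiv:2608.08877.

\bibitem{hk} J.-M.~Hwang and J.~Keum, {\em Seshadri-exceptional foliations}, Math. Ann. {\bf 325} (2003), 287--297.

\bibitem{isaacs} I.~M.~Isaacs, {\em Finite group theory}, Grad. Stud. Math. {\bf 92}, Amer. Math. Soc., 2008.

\bibitem{jordan} C.~Jordan, {\em M\'emoire sur les \'equations diff\'erentielles lin\'eaires \`a int\'egrale alg\'ebrique}, J. Reine Angew. Math. {\bf 84} (1878), 89--215.

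\bibitem{kollar-rc} J.~Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{kollar-res} J.~Koll\'ar, {\em Lectures on resolution of singularities}, Ann. of Math. Stud. {\bf 166}, Princeton Univ. Press, 2007.

\bibitem{lazarsfeld} R.~Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{moraga} J.~Moraga, {\em Cluster type varieties}, arXiv:2602.23584.

\bibitem{muller} P.~M\"uller, {\em A note about Jordan's bound on the size of finite linear groups}, arXiv:2603.15813.

\bibitem{nadel} A.~M.~Nadel, {\em The boundedness of degree of Fano varieties with Picard number one}, J. Amer. Math. Soc. {\bf 4} (1991), 681--692.

\bibitem{nakamaye} M.~Nakamaye, {\em Seshadri constants and the geometry of surfaces}, J. Reine Angew. Math. {\bf 564} (2003), 205--214.

\bibitem{ps} Y.~Prokhorov and C.~Shramov, {\em Jordan property for Cremona groups}, Amer. J. Math. {\bf 138} (2016), 403--418.

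\bibitem{reichstein} Z.~Reichstein, {\em The Jordan property of Cremona groups and essential dimension}, arXiv:1803.09008.

\bibitem{serre} J.-P.~Serre, {\em A Minkowski-style bound for the orders of the finite subgroups of the Cremona group of rank $2$ over an arbitrary field}, Mosc. Math. J. {\bf 9} (2009), no.~1.

\bibitem{zs} O.~Zariski and P.~Samuel, {\em Commutative algebra, Vol.~II}, Van Nostrand, 1960.

\end{thebibliography}

\end{document}
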